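\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}(n)}
\newcommand{\su}{\mathfrak{su}(n)}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

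\title[Absence of traps in quantum control]{On the absence of traps in generic quantum control landscapes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81Q93, 93B05, 49K15, 32B15}

\begin{document}

\begin{abstract}
We study the optimisation landscape of the Schr\"odinger equation generated by $H_0+u(t)H_1$, where $u$ is a scalar control. We prove the conjecture that these landscapes are generically free of traps, for any finite number of levels. For every drift $H_0$ with simple spectrum, every interaction $H_1$ in an open set of full measure and every large enough final time, the map from controls to propagators is open at all controls, including the singular ones. Hence every local maximum of a transition probability, an expectation value or a gate fidelity is global. We apply this to piecewise constant controls and to the Galerkin approximations of infinite-dimensional systems, and we show that the conclusion fails under a bound on the amplitude of the control.
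\end{abstract}

\maketitle

\section{Introduction}

This article concerns the question of whether the controls that steer a quantum system can be found by local optimisation. A standard approach to an infinite-dimensional system is to control its Galerkin approximations and then to estimate the error \cite{CMSB09}. Balmaseda, Lonigro and P\'erez-Pardo \cite{BLP23} develop this approach for Hamiltonians with constant form domain, and they point to numerical optimal control as its natural use. A controllability theorem, however, says only that a good control exists. In practice one fixes a final time $T$, considers the $n$-level equation
\begin{equation}\label{eq:system}
 i\frac{\d}{\d t}U(t)=\bigl(H_0+u(t)H_1\bigr)U(t),\qquad U(0)=\mathbb I,
\end{equation}
and increases a figure of merit, such as $|\scalar{\Psi}{U(T)\Phi}|^2$, by small changes of $u$, cf.\ \cite{Koc22}. The search can end at a \emph{trap}, that is, at a local maximum that is not optimal.

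Rabitz, Hsieh and Rosenthal \cite{RHR04} proposed that controllable systems with unconstrained controls have no traps. Their argument applies where the differential of $u\mapsto U(T)$ is surjective. The remaining controls are called singular \cite{Wu12}, and every system with $n\geq3$ has some. Pechen and Tannor \cite{PT11} exhibited suboptimal singular controls that satisfy the second-order conditions for a maximum, see also \cite{VP23}, and de Fouquieres and Schirmer \cite{FS13} constructed controllable systems with true traps. These examples are special, and numerical searches rarely meet traps \cite{Riv14}. The conjecture has therefore taken the form that \emph{almost every} system is free of traps when enough time is available. Russell, Rabitz and Wu \cite{RRW17} argued for it by transversality, under additional hypotheses; see the objections in \cite{Zhd18}. To our knowledge it has been proved only for $n=2$, by Pechen and Il'in \cite{PI12,PI14}.

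We prove the conjecture for every $n$ in Theorem~\ref{thm:main}. The drift is any matrix with simple spectrum, so resonant gaps are allowed. The interaction ranges over an open set of full measure, either of Hermitian or of real symmetric matrices. Neither this set nor the required time depends on the initial state, the target or the observable. The underlying fact is that, for large $T$, the map $u\mapsto U(T)$ is open at every control.

The proof has an analytic and an algebraic part. In the first we show that the second variation along any singular trajectory acquires a large index in a time that does not depend on the control. Openness then follows from the second-order theory of \cite{AS96,AS04}. This part is an analogue of the existence of conjugate points for invariant Riemannian metrics on compact semisimple groups \cite{LLP24}. The difficulty here is that the controls are unbounded and the Legendre coefficient may vanish, and we handle it by combining Goh's transformation \cite{Goh66} with a blow-up argument. In the second part we exclude certain very degenerate trajectories. Results of this kind are known for generic vector fields \cite{BK97,CJT08}, but they rely on local perturbations, which are not available within the finite-dimensional family \eqref{eq:system}. We use instead a degeneration to commuting Hamiltonians.

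Section~\ref{sec:prelim} contains the definitions and the open mapping theorem that we need. The two parts of the proof occupy Section~\ref{sec:open}. In Section~\ref{sec:applications} we deduce the absence of traps and its consequences for infinite-dimensional systems. The scope of the results is discussed in Section~\ref{sec:remarks}.

\section{Mathematical Preliminaries}\label{sec:prelim}

Let $n\geq2$ and let $H_0,H_1$ be Hermitian $n\times n$ matrices. Their traces only contribute a global phase to the propagator, so we take both to be traceless. We write
\[
 A=-iH_0,\qquad B=-iH_1,\qquad C=[B,A],\qquad N=n^2-1 .
\]
The Lie algebra $\su$ carries the scalar product $\scalar XY=-\tr(XY)$, with norm $|\cdot|$. For $p\in\su$ we put $\omega_p(X,Y)=\scalar{p}{[X,Y]}$, so that $|\omega_p(X,Y)|\leq2|p||X||Y|$. For a diagonal matrix $p$ with entries $p_j$ and any complex matrices $X,Y$,
\begin{equation}\label{eq:diagonal}
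 \tr(p[X,Y])=\sum_{j\neq k}(p_j-p_k)X_{jk}Y_{kj}.
\end{equation}
All controls are real-valued.

\begin{definition}
For $u\in L^1(0,T)$ let $U_u$ be the solution of Eq.~\eqref{eq:system}. The \emph{end-point map} is $E_T(u)=U_u(T)\in\SU$. The \emph{landscape} of a continuous function $F\colon\SU\to\R$ is $J=F\circ E_T$. A \emph{trap} in a normed space of controls is a local maximum $u$ of $J$, not necessarily strict, with $J(u)<\max_{\SU}F$.
\end{definition}

Fix a control $u$ and set $b(t)=U_u(t)^{-1}BU_u(t)$. This function is $C^1$, with $b'=U_u^{-1}CU_u$. The matrix $R=U_u^{-1}U_{u+w}$ solves $R'=wbR$. Hence $E_T$ is analytic on $L^1$, and the Magnus expansion gives
\begin{equation}\label{eq:magnus}
 E_T(u+w)=E_T(u)\exp\Bigl(X(w)+\frac12\iint_{s<t}w(t)w(s)[b(t),b(s)]\,\d s\,\d t+O(\norm w_{L^1}^3)\Bigr),
\end{equation}
where $X(w)=\int w(t)b(t)\,\d t$.

\begin{definition}
A pair $(u,p)$ with $p\in\su$ and $|p|=1$ is \emph{singular} on an interval if $\scalar p{b(t)}=0$ on that interval. The \emph{second variation} in the direction $p$ is the continuous quadratic form on $L^1$ given by
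\[
 Q_p(w)=\iint_{s<t}w(t)w(s)\,\omega_p\bigl(b(t),b(s)\bigr)\,\d s\,\d t .
\]
\end{definition}

For instance, if $n\geq3$, then every constant control $c$ belongs to a singular pair: take $p$ orthogonal to $B$ and commuting with $A+cB$.

We shall use two identities. If $w_0,w_1,\dots$ are finitely many functions supported in non-overlapping intervals, listed in increasing order, then
\begin{equation}\label{eq:blocks}
 Q_p\Bigl(\sum_jw_j\Bigr)=\sum_jQ_p(w_j)+\sum_{k<j}\omega_p\bigl(X(w_j),X(w_k)\bigr).
\end{equation}
If $y\in C_c^\infty(0,T)$, then $\int_0^ty'b=y(t)b(t)-\int_0^tyb'$. A further integration by parts gives Goh's formulas
\begin{equation}\label{eq:goh}
 X(-y')=\int yb',\qquad
 Q_p(-y')=\int y^2\omega_p(b,b')+\iint_{s<t}y(t)y(s)\,\omega_p\bigl(b'(t),b'(s)\bigr)\,\d s\,\d t .
\end{equation}

A map is \emph{open at a point} if it sends each neighbourhood of the point onto a neighbourhood of its image.

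\begin{theorem}[{\cite[Theorem 20.3]{AS04}}]\label{thm:AS}
Let $f\colon\R^m\to\R^N$ be smooth near $0$, and let $r$ be the codimension of the range of $Df(0)$. Suppose that, for each $p\neq0$ orthogonal to this range, the form $w\mapsto\scalar p{D^2f(0)(w,w)}$ is negative definite on some $r$-dimensional subspace of $\ker Df(0)$. Then $f$ is open at $0$.
\end{theorem}

\begin{remark}\label{rem:criterion}
Let $\mathcal S\subset L^1(0,T)$ be a finite-dimensional subspace. The kernel of $X$ has codimension at most $N$. By Eq.~\eqref{eq:magnus}, the map $w\in\mathcal S\mapsto E_T(u+w)$ is therefore open at $0$ provided that, for every unit $p\perp X(\mathcal S)$, the form $Q_p$ is negative definite on some $2N$-dimensional subspace of $\mathcal S$.
\end{remark}

\section{Openness of the end-point map}\label{sec:open}

\subsection{The second variation over long times}

For $s\in\R$ write $A_s=e^{-sB}Ae^{sB}$ and $C_s=e^{-sB}Ce^{sB}$. If $v'=u$, then $W=e^{-vB}U_u$ solves $W'=A_vW$. This equation makes sense for any continuous $v$, and such generalised trajectories will appear as limits.

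\begin{definition}\label{def:arc}
An \emph{isotropic arc} of $(A,B)$ consists of an open interval $I\neq\emptyset$, a continuous function $v\colon I\to\R$, a solution $W\colon I\to\SU$ of $W'=A_vW$ and a nonzero $p\in\su$, such that $b=W^{-1}BW$ satisfies
\[
 \scalar p{b(t)}=0,\qquad\omega_p\bigl(b(t),b(s)\bigr)=0\qquad(s,t\in I).
\]
\end{definition}

\begin{assumption}\label{assump}
The pair $(A,B)$ has the following properties.
\begin{enumerate}[label=\textit{(A\arabic*)},nosep,leftmargin=*]
\item\label{A1} In an orthonormal eigenbasis of $B$, with eigenvalues $B_j$, the differences $B_j-B_k$, $j\neq k$, are pairwise distinct, and $A_{jk}\neq0$ for all $j\neq k$.
\item\label{A2} There is no isotropic arc.
\end{enumerate}
\end{assumption}

In this subsection we work in the basis of \ref{A1}, and $\pi$ denotes the projection onto the off-diagonal part of a matrix.

\begin{remark}\label{rem:A1}
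The matrix $C_s$ has entries $e^{-s(B_j-B_k)}(B_j-B_k)A_{jk}$. Distinct exponentials are linearly independent on every interval, so \ref{A1} has the following consequences.
\begin{enumerate}[label=\textit{(\roman*)},nosep,leftmargin=*]
\item As $s$ runs over any interval of positive length, the matrices $C_s$ span $\pi(\su)$. In particular, $A$ and $B$ generate $\su$.
\item If $p\in\su$ is diagonal and nonzero, then $\omega_p(C_s,C_{s'})$ is a nonzero analytic function of $s-s'$, by Eq.~\eqref{eq:diagonal}.
\item The minimum $m$ of $|[A,p]|$ over diagonal $p\in\su$ with $|p|=1$ is positive.
\end{enumerate}
\end{remark}

The next lemma is the main estimate. Its constants do not depend on the size of the control.

\begin{lemma}\label{lem:twist}
Under Assumption~\ref{assump} there are $L,\eta>0$ and a neighbourhood of $(A,B)$ such that the following holds for every system in that neighbourhood. If $(u,p)$ is singular on an interval $I$ of length $L$, then there are $w_1,w_2\in L^1$, supported in $I$, such that
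\begin{equation}\label{eq:twist}
 |X(w_i)|\leq1,\qquad |Q_p(s_1w_1+s_2w_2)|\leq s_1^2+s_2^2\quad(s_1,s_2\in\R),\qquad \omega_p\bigl(X(w_1),X(w_2)\bigr)\geq\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Lambda=3/m$ and $L=4\Lambda+1$. If the lemma fails, there are systems $(A^k,B^k)\to(A,B)$ and pairs $(u_k,p_k)$, singular on intervals $I_k$ of length $L$, for which \eqref{eq:twist} cannot be achieved with $\eta=1/k$. After conjugating by unitaries that tend to $\mathbb I$, we may assume that each $B^k$ is diagonal. Objects belonging to the $k$-th system carry the index $k$.

It suffices to find, along a subsequence, functions $w_{1,k},w_{2,k}$ supported in $I_k$ with the following properties: the vectors $X_k(w_{i,k})$ and the coefficients of the form $Q_{p_k}(s_1w_{1,k}+s_2w_{2,k})$ are bounded, and $\omega_{p_k}(X_k(w_{1,k}),X_k(w_{2,k}))$ has a positive limit. Multiplying these functions by a small constant then gives a contradiction.

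\emph{Step 1: choice of a scale.} Let $P_k=U_kp_kU_k^{-1}$ and $r_k=|\pi P_k|\leq1$. We have $P_k'=[A^k+u_kB^k,P_k]$. If $r_k$ vanished on an interval, then $P_k'=[A^k,P_k]$ would be both diagonal and off-diagonal there, hence zero. For large $k$ this is excluded by Remark~\ref{rem:A1}(iii). So there is a point $t_0$ in the central unit subinterval of $I_k$ with $r_k(t_0)>0$.

We now use the doubling device of \cite{HV92}. Given $t_j$, choose $t_{j+1}$ with $|t_{j+1}-t_j|\leq\Lambda r_k(t_j)$ and $r_k(t_{j+1})>2r_k(t_j)$, as long as this is possible. Since $r_k\leq1$, the process stops and $\sum_jr_k(t_j)\leq2$. All the intervals examined therefore lie in $I_k$. Move the last point to $t=0$, and multiply $U_k$ on the right by a constant so that $U_k(0)=\mathbb I$. This conjugates $b_k$, and we conjugate $p_k$ by the same unitary, which does not affect \eqref{eq:twist}. We obtain
\begin{equation}\label{eq:scale}
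 \rho_k:=r_k(0)=|\pi p_k|>0,\qquad r_k(t)\leq2\rho_k\quad\text{for }|t|\leq\Lambda\rho_k .
\end{equation}

\emph{Step 2: compactness.} For $|\sigma|\leq\Lambda$ define
\[
 v_k(\sigma)=\int_0^{\rho_k\sigma}u_k,\qquad W_k(\sigma)=e^{-v_k(\sigma)B^k}U_k(\rho_k\sigma),\qquad q_k=\rho_k^{-1}\pi\bigl(W_kp_kW_k^{-1}\bigr).
\]
Then $|q_k(0)|=1$, $|q_k|\leq2$, and
\begin{equation}\label{eq:rescaled}
 W_k'=\rho_kA^k_{v_k}W_k,\qquad q_k'=\pi\bigl[A^k_{v_k},W_kp_kW_k^{-1}\bigr],\qquad \scalar{q_k}{C^k_{v_k}}=0 .
\end{equation}
The last identity holds because $\scalar{p_k}{b_k'}=0$ and $C^k_s$ is off-diagonal. The functions $q_k$ and $W_k$ are uniformly Lipschitz. Along a subsequence, $\rho_k\to\rho$, $p_k\to p$, and $q_k\to q$, $W_k\to W$ uniformly. Let $\Omega$ be the connected component of $0$ in $\{\sigma\in[-\Lambda,\Lambda]:q(\sigma)\neq0\}$.

We claim that the $v_k$ are equicontinuous on compact subintervals of $\Omega$. Otherwise, along a subsequence, there are $\delta>0$ and $\sigma_k,\sigma_k'\to\sigma_*\in\Omega$ with $v_k(\sigma'_k)-v_k(\sigma_k)\geq\delta$. We may assume that $e^{v_k(\sigma_k)B^k}$ converges to a diagonal unitary $g$. For each $s\in[0,\delta]$, the continuous function $v_k$ takes the value $v_k(\sigma_k)+s$ between $\sigma_k$ and $\sigma_k'$. The last identity in \eqref{eq:rescaled} then gives $\scalar{gq(\sigma_*)g^{-1}}{C_s}=0$. By Remark~\ref{rem:A1}(i), $q(\sigma_*)=0$, which is false. This proves the claim. Since $v_k(0)=0$, we may assume that $v_k\to v$ locally uniformly on $\Omega$, and then $W'=\rho A_vW$ there.

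\emph{Step 3: the case $\rho>0$.} In the time variable $t=\rho\sigma$, the limit is a generalised trajectory of $(A,B)$ on the interior of $\rho\Omega$. On this interval $b_k\to b$ locally uniformly, where $b(t)=W(t/\rho)^{-1}BW(t/\rho)$, and $\scalar pb=0$. By \ref{A2}, there are two times $s,t$ with $\omega_p(b(s),b(t))>0$. Two fixed nonnegative bump functions, concentrated near $s$ and $t$, have the required properties.

\emph{Step 4: the case $\rho=0$.} Now $W=\mathbb I$ and $p$ is diagonal. Suppose that $v=0$ on $\Omega$. Then \eqref{eq:rescaled} gives $q(\sigma)=q(0)+\sigma[A,p]$ on $\Omega$. On at least one side of the origin this implies $|q(\sigma)|^2\geq1+m^2\sigma^2$. On that side $\Omega$ contains the end-point of $[-\Lambda,\Lambda]$, where $|q|\geq3$. This contradicts $|q|\leq2$.

Hence $v(\Omega)$ is an interval of positive length. By Remark~\ref{rem:A1}(ii), there are smooth functions $y_1,y_2$, compactly supported in the interior of $\Omega$, such that $\omega_p(\int y_1C_v,\int y_2C_v)>0$. Put
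\[
 y_{i,k}(t)=\rho_k^{-1}y_i(t/\rho_k),\qquad w_{i,k}=-y_{i,k}' .
\]
Since $b_k'(\rho_k\sigma)=W_k^{-1}C^k_{v_k}W_k\to C_v$, Eq.~\eqref{eq:goh} gives $X_k(w_{i,k})\to\int y_iC_v$. It remains to bound the second variation. The double integral in Eq.~\eqref{eq:goh} is bounded because $\norm{y_{i,k}}_{L^1}$ is constant. In the single integral we have $\norm{y_{i,k}}_{L^2}^2=O(\rho_k^{-1})$, while
\[
 \omega_{p_k}(b_k,b_k')=\scalar{P_k}{[B^k,C^k]}=\scalar{\pi P_k}{[B^k,C^k]}=O(\rho_k)
\]
on the supports, by \eqref{eq:scale}. So this term is bounded too.
\end{proof}

We now combine many intervals. The cross terms in Eq.~\eqref{eq:blocks} measure a signed area. It can be made quadratic in the number of intervals, whereas the sum of the other terms is only linear.

\begin{proposition}\label{prop:index}
Under Assumption~\ref{assump} there is $T_0>0$ such that the following holds for every system in the neighbourhood of Lemma~\ref{lem:twist}. If $T\geq T_0$ and $(u,p)$ is singular on $[0,T]$, then $Q_p$ is negative definite on a $2N$-dimensional subspace of $L^1(0,T)$.
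\end{proposition}

\begin{proof}
Choose an integer $M>2N$ with $\eta\cot(\pi N/M)>4$. Cover the set of pairs $(X,Y)$ with $|X|,|Y|\leq1$ by $M'$ sets of diameter at most $\delta=1/(4M)$, and let $T_0=MM'L$. Apply Lemma~\ref{lem:twist} to $MM'$ consecutive intervals of length $L$. For at least $M$ of them, the pairs $(X(w_1),X(w_2))$ lie in the same set of the cover. Label $M$ such intervals by $j=0,\dots,M-1$, in increasing order, and call the corresponding functions $w_1^j,w_2^j$. Put $\kappa=\omega_p(X(w_1^0),X(w_2^0))\geq\eta$.

For $\zeta\in\CC^M$ let $w_\zeta=\sum_j(\operatorname{Re}\zeta_j\,w_1^j+\operatorname{Im}\zeta_j\,w_2^j)$. In Eq.~\eqref{eq:blocks}, the cross term with indices $k<j$ differs from $\kappa\operatorname{Im}(\bar\zeta_j\zeta_k)$ by at most $8\delta|\zeta_j||\zeta_k|$. These errors add up to at most $4\delta M|\zeta|^2=|\zeta|^2$. Hence
\[
 Q_p(w_\zeta)\leq2|\zeta|^2+\kappa\operatorname{Im}\sum_{k<j}\bar\zeta_j\zeta_k .
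\]
Take $\zeta_j=\sum_{l=1}^Nc_le^{2\pi ilj/M}$ with $c\in\CC^N$, so that $|\zeta|^2=M|c|^2$. Summing geometric series, we find
\[
 \operatorname{Im}\sum_{k<j}\bar\zeta_j\zeta_k=M\sum_{l=1}^N|c_l|^2\operatorname{Im}\frac1{e^{2\pi il/M}-1}
 =-\frac M2\sum_{l=1}^N|c_l|^2\cot\frac{\pi l}M\leq-\frac12\cot\Bigl(\frac{\pi N}M\Bigr)|\zeta|^2 .
\]
Thus $Q_p(w_\zeta)<0$ for $c\neq0$. In particular the real-linear map $c\mapsto w_\zeta$ is injective, and its range is the required subspace.
\end{proof}

We call a sequence of finite-dimensional subspaces $\mathcal S_k\subset L^1(0,T)$ \emph{exhausting} if every $w\in L^1(0,T)$ is the limit of a sequence $w_k\in\mathcal S_k$. The step functions on partitions whose mesh tends to zero are an example. There are also exhausting sequences inside $C_c^\infty(0,T)$.

\begin{theorem}\label{thm:open}
Let $(A,B)$ satisfy Assumption~\ref{assump}. Consider any system in the neighbourhood of Lemma~\ref{lem:twist} and any $T\geq T_0$. Let $\{\mathcal S_k\}$ be exhausting and let $\mathcal K\subset L^1(0,T)$ be weakly compact. Then, for all large $k$, the map $w\in\mathcal S_k\mapsto E_T(u+w)$ is open at $0$ for every $u\in\mathcal K$. In particular, $E_T\colon L^1(0,T)\to\SU$ is open.
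\end{theorem}

\begin{proof}
Suppose not. By Remark~\ref{rem:criterion}, along a subsequence there are $u_k\in\mathcal K$ and unit vectors $p_k\perp X_k(\mathcal S_k)$ such that the second variation $Q_{p_k}$ at $u_k$ is not negative definite on any $2N$-dimensional subspace of $\mathcal S_k$. We may assume that $p_k\to p$ and that $u_k\to u$ weakly. The $u_k$ are equi-integrable, so the propagators are equicontinuous. Passing to the limit in the integral form of Eq.~\eqref{eq:system} shows that $U_{u_k}\to U_u$ uniformly.

It follows that $X_k\to X$ and $Q_{p_k}\to Q_p$ uniformly on bounded subsets of $L^1$. Since $\{\mathcal S_k\}$ is exhausting, $p\perp X(L^1)$, that is, $(u,p)$ is singular on $[0,T]$. Approximate a basis of the subspace given by Proposition~\ref{prop:index} by elements of $\mathcal S_k$. For large $k$ these span a $2N$-dimensional space on which $Q_{p_k}$ is negative definite, a contradiction.
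\end{proof}

\subsection{Generic interactions}

We now prove that Assumption~\ref{assump} holds for almost every $H_1$. From here on we work in an orthonormal eigenbasis of $H_0$, whose spectrum is assumed to be simple. We denote by $\Bbbk$ the countable field generated by the entries of $H_0$, and by $E_{jk}$ the matrix units.

Let $\g=\mathfrak{sl}_n(\CC)$. The group $\mathrm{SL}_n(\CC)$ acts by conjugation on the projective manifold $\mathcal M_d=\mathbb P(\g)\times\mathrm{Gr}_d(\g)$, where $\mathrm{Gr}_d$ is the Grassmannian of $d$-dimensional subspaces. We write $X\cdot z\in T_z\mathcal M_d$ for the infinitesimal action of $X\in\g$. Degrees of subvarieties refer to the Segre--Pl\"ucker embedding. In the next definition the three matrices are unrelated.

\begin{definition}\label{def:exceptional}
For $G_1,G_2\in\g$ let
\[
 Y_d(G_1,G_2)=\bigl\{([p],V)\in\mathcal M_d:\ G_1,G_2\in V,\ \ \tr(pX)=\tr(p[X,X'])=0\text{ for all }X,X'\in V\bigr\}.
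\]
A triple $(G_0,G_1,G_2)\in\g^3$ is \emph{exceptional} if, for some $d$, there is a nonempty irreducible closed subvariety $Z\subset Y_d(G_1,G_2)$ such that every smooth point $z$ of $Z$ satisfies
\begin{equation}\label{eq:tangent}
 (c_0G_0+c_1G_1)\cdot z\in T_zZ\quad\text{for some }(c_0,c_1)\in\CC^2\smallsetminus\{0\}.
\end{equation}
We call $Z$ a \emph{witness}.
\end{definition}

Condition \eqref{eq:tangent} says that two sections of the normal bundle are linearly dependent at $z$. It is therefore enough to check it on a Zariski dense set of smooth points. Multiplying the $G_i$ by nonzero numbers does not affect the definition.

\begin{lemma}\label{lem:arc}
If $(A,B)$ has an isotropic arc, then $(H_0,H_1,[H_1,H_0])$ is exceptional.
\end{lemma}

\begin{proof}
With the notation of Definition~\ref{def:arc}, let $U=e^{vB}W$ and let $V$ be the complex span of the matrices $b(t)$. It contains $b=U^{-1}BU$ and $b'=U^{-1}CU$. So the curve $z(t)=U(t)\cdot([p],V)$ lies in $Y_d(B,C)$, with $d=\dim V$.

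Among the Zariski closures of the images of nonempty open subintervals, choose a minimal one, $Z$, and restrict $z$ to the corresponding interval. The set $Z$ is irreducible, because one of any two closed sets that cover an interval has nonempty interior. As $s\to t$, continuity of $v$ gives
\[
 U(s)U(t)^{-1}=e^{(v(s)-v(t))B}\bigl(\mathbb I+(s-t)A+o(s-t)\bigr).
\]
Normalise the vector $(s-t,v(s)-v(t))$ to unit length and let $(c_0,c_1)$ be a limit point. If $z(t)$ is a smooth point of $Z$, then $(c_0A+c_1B)\cdot z(t)$ is tangent to $Z$, being a limit of rescaled secants. These points are Zariski dense in $Z$.
\end{proof}

\begin{lemma}\label{lem:limit}
A limit of exceptional triples is exceptional, provided that their witnesses lie in the same $\mathcal M_d$ and have the same dimension and degree.
\end{lemma}

\begin{proof}
Let $Z_\nu$ be the witnesses, let $e$ be their dimension, and let $(G_0,G_1,G_2)$ be the limit triple. The $Z_\nu$ all have the same volume. Bishop's theorem states that a limit of analytic sets of pure dimension $e$ and bounded volume is analytic of pure dimension $e$ \cite[\S15.5]{Chi89}. So a subsequence converges in the Hausdorff metric to such a set $Z\neq\emptyset$, which is algebraic by Chow's theorem. Clearly $Z\subset Y_d(G_1,G_2)$. We normalise all vectors $(c_0,c_1)$ to unit length. If $e=0$, we can pass directly to the limit in \eqref{eq:tangent}.

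Let $e>0$. Around a smooth point of $Z$ choose an arbitrarily small product of polydiscs $\Delta\times\Delta'$, relatively compact in a chart $(x,y)$ in which $Z=\{y=0\}$. For large $\nu$, the set $Z_\nu\cap(\Delta\times\Delta')$ is nonempty, and the supremum of $|y|$ on it tends to zero. Its projection to $\Delta$ is then proper, and hence is a finite branched covering. Off a proper analytic subset of $\Delta$, it consists locally of disjoint holomorphic graphs $y=y_l(x)$.

Let $\varphi_\nu(x)$ be the mean of $|y_l(x)|^2$ over the sheets. This function extends subharmonically to $\Delta$ and tends to zero uniformly. Its Laplacian is thus a positive measure whose mass on each compact set tends to zero. Off the branch locus, this Laplacian is four times the mean of $|Dy_l|^2$. Consequently there are smooth points $z_\nu\in Z_\nu$, lying over a fixed compact subset of $\Delta$, at which the tangent space is the graph of a linear map that tends to zero. A limit point of $\{z_\nu\}$ satisfies \eqref{eq:tangent} for $Z$ and the limit triple. Such points are dense in $Z$, so any irreducible component of $Z$ is a witness.
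\end{proof}

\begin{lemma}\label{lem:commuting}
There are a diagonal matrix $K\in\g$ and an antisymmetric matrix $G\in\g$ such that $(H_0,K,G)$ is not exceptional.
\end{lemma}

\begin{proof}
If $n=2$, take any nonzero $K$ and $G$. Then $K$, $G$ and $[K,G]$ span $\g$, and $Y_d(K,G)$ is empty. Let $n\geq3$, and choose $K$ with $K_1,\dots,K_{n-1}$ algebraically independent over $\Bbbk$. No nonzero linear functional on the traceless diagonal matrices, with coefficients in $\Bbbk$, vanishes at $K$. In particular, $\mathfrak h=\CC H_0+\CC K$ is a plane, all $K_l$ are nonzero, and the roots $\alpha_{jk}(\lambda)=\lambda_j-\lambda_k$, $j\neq k$, are pairwise distinct on $\mathfrak h$.

\emph{Step 1: choice of $G$.} For $\lambda\in\mathfrak h\smallsetminus\{0\}$, let $V_\lambda(G)$ be the span of $K$ and of the components of $G$ in the eigenspaces of $\operatorname{ad}\lambda$. We claim that some antisymmetric $G$, with all off-diagonal entries nonzero, satisfies
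\begin{equation}\label{eq:steptwo}
 V_\lambda(G)+[V_\lambda(G),V_\lambda(G)]=\g\qquad\text{for all }\lambda\in\mathfrak h\smallsetminus\{0\}.
\end{equation}
For fixed $\lambda$ this is a Zariski open condition on $G$. It depends on $\lambda$ only through the partition of the roots by their values at $\lambda$, and there are finitely many partitions. So it suffices to find one antisymmetric $G$ for each $\lambda$.

Suppose first that the entries of $\lambda$ are distinct. Choose $j$ such that $\lambda_j$ is an extreme point of their convex hull in $\CC$. Then the numbers $\pm(\lambda_j-\lambda_k)$, $k\neq j$, are all distinct. For $G=\sum_{k\neq j}(E_{jk}-E_{kj})$, the space $V_\lambda(G)$ contains $E_{jk}$ and $E_{kj}$ for all $k\neq j$. These matrices and their commutators span $\g$.

Suppose now that $\alpha(\lambda)=0$ for a root $\alpha=\alpha_{lm}$. Since $\alpha(H_0)\neq0$, the matrix $\lambda$ is proportional to $\alpha(K)H_0-\alpha(H_0)K$. If a functional $\mu$ with integer coefficients vanishes at $\lambda$, then $\mu(H_0)\alpha-\alpha(H_0)\mu$ vanishes at $K$, so $\mu$ is a multiple of $\alpha$. Hence the roots $\alpha_{jk}$ with $j,k\neq l$ take distinct nonzero values at $\lambda$. Take
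\[
 G=G'+\sum_{j<k,\ j,k\neq l}(E_{jk}-E_{kj}),\qquad G'=E_{lm}-E_{ml}.
\]
Then $V_\lambda(G)$ contains $K$, $G'$ and all off-diagonal $E_{jk}$ with $j,k\neq l$. For $k\neq l,m$ we have
\[
 [G',E_{mk}]=E_{lk},\qquad[G',E_{km}]=E_{kl},\qquad[K,G']=(K_l-K_m)(E_{lm}+E_{ml}).
\]
This gives all off-diagonal matrices. The commutators $[E_{jk},E_{kj}]$ with $j,k\neq l$, together with $K$, span the diagonal ones, because $K_l\neq0$. The claim follows, and we fix such a $G$.

\emph{Step 2: curves through every point of a witness.} Suppose that $Z\subset Y_d(K,G)$ is a witness for $(H_0,K,G)$. On a dense open subset of its smooth locus, the linear map from $\mathfrak h$ to the normal space has constant rank, which is less than two. There we can choose $(c_0,c_1)$ in \eqref{eq:tangent} to be locally holomorphic in $z$, and integrate the resulting vector field on $Z$. Since $\mathfrak h$ is abelian, the integral curve through $z$ has the form $e^{\gamma(s)}\cdot z$, with $\gamma(s)\in\mathfrak h$, $\gamma(0)=0$ and $\gamma'(0)\neq0$.

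Thus, for a dense set of $z\in Z$, the analytic set $\{\gamma\in\mathfrak h:e^\gamma\cdot z\in Z\}$ has positive dimension at $0$. These sets are the fibres of the projection from $\{(z,\gamma)\in Z\times\mathfrak h:e^\gamma\cdot z\in Z\}$ to $Z$. The local fibre dimension of a holomorphic map is upper semicontinuous \cite[Chapter 3]{Fis76}. So for \emph{every} $z=([p],V)\in Z$ there is a nonconstant holomorphic map $\gamma$ from a disc to $\mathfrak h$, with $\gamma(0)=0$ and $e^{\gamma(s)}\cdot z\in Z$. In particular,
\begin{equation}\label{eq:curve}
 e^{-\gamma(s)}Ge^{\gamma(s)}\in V\qquad\text{for all }s .
\end{equation}

\emph{Step 3: one of these curves is straight.} Choose $z=([p],V)\in Z$ so that $p$ has as few nonzero entries as possible. We show that $\gamma$ lies in a line through the origin.

Suppose that $p$ is not diagonal. Since $\tr(pG)=0$, it has at least two nonzero off-diagonal entries. Call the corresponding roots $\alpha\neq\beta$. Let $Z'\subset Z$ be the closed subvariety defined by the vanishing of all the entries that vanish in $p$. By minimality, none of the other entries vanishes anywhere on $Z'$. The ratio of our two entries is therefore a regular function on the projective variety $Z'$, and so takes finitely many values. The curve $e^{\gamma(s)}\cdot z$ stays in $Z'$, and along it this ratio is multiplied by $e^{(\alpha-\beta)(\gamma(s))}$. Hence $\gamma$ lies in the line $\mathfrak h\cap\ker(\alpha-\beta)$.

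Suppose that $p$ is diagonal. By Eqs.~\eqref{eq:diagonal} and~\eqref{eq:curve},
\[
 \sum_{j\neq k}(p_j-p_k)G_{jk}G_{kj}\,e^{\alpha_{jk}(\gamma(s')-\gamma(s))}=0\qquad\text{for all }s,s'.
\]
If $\gamma$ did not lie in a line, it would have two independent tangent vectors, and the differences $\gamma(s')-\gamma(s)$ would cover an open subset of $\mathfrak h$. All the coefficients in the sum would then vanish. This is impossible, since $p$ is traceless and nonzero.

So $\gamma$ covers an open subset of some line $\CC\lambda$. By Eq.~\eqref{eq:curve}, $V$ contains $V_\lambda(G)$. Then Eq.~\eqref{eq:steptwo} gives $\tr(pX)=0$ for all $X\in\g$, which contradicts $p\neq0$.
\end{proof}

Let $\mathcal P$ denote either the space of traceless Hermitian matrices or the space of traceless real symmetric matrices.

\begin{theorem}\label{thm:generic}
If $H_0$ has simple spectrum, then Assumption~\ref{assump} holds for Lebesgue almost every $H_1\in\mathcal P$.
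\end{theorem}

\begin{proof}
For a Gaussian matrix in $\mathcal P$, the differences of the eigenvalues are almost surely distinct, and a matrix $O$ of eigenvectors can be taken Haar distributed in $\mathrm U(n)$ or $\mathrm{SO}(n)$. Each off-diagonal entry of $O^*H_0O$ is a nonzero real analytic function on this connected group. Hence \ref{A1} holds almost everywhere.

The complexification $\mathcal P_\CC$ is either $\g$ or the space of symmetric matrices in $\g$. Call a point of $\mathcal P_\CC$ \emph{general} if its coordinates in a rational basis are algebraically independent over $\Bbbk$. Since $\Bbbk$ is countable, almost every point of $\mathcal P$ is general, and general points are dense in $\mathcal P_\CC$. We show that \ref{A2} holds for every general $H_1\in\mathcal P$.

If it fails, then $(H_0,H_1,[H_1,H_0])$ has a witness $Z$, by Lemma~\ref{lem:arc}. Any general $H\in\mathcal P_\CC$ is the image of $H_1$ under a field automorphism of $\CC$ that fixes $\Bbbk$. The conditions in Definition~\ref{def:exceptional} are algebraic with rational coefficients. So this automorphism maps $Z$ to a witness for $(H_0,H,[H,H_0])$, of the same dimension and degree.

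Let $K,G$ be as in Lemma~\ref{lem:commuting}. As $H_0$ has simple spectrum and $G$ is antisymmetric, there is a symmetric off-diagonal matrix $S$ with $[S,H_0]=G$. Choose general points $H^\nu=K+S/\nu+o(1/\nu)$ of $\mathcal P_\CC$. The exceptional triples $(H_0,H^\nu,\nu[H^\nu,H_0])$ converge to $(H_0,K,G)$, which is then exceptional by Lemma~\ref{lem:limit}. This contradicts Lemma~\ref{lem:commuting}.
\end{proof}

\section{Applications to Quantum Control}\label{sec:applications}

The usual objectives of quantum control are the expectation value and the gate fidelity,
\begin{equation}\label{eq:objectives}
 F(U)=\tr(U\varrho\,U^*O),\qquad F(U)=|\tr(\Gamma^*U)|^2 .
\end{equation}
Here $\varrho$ is a density matrix, $O$ is Hermitian and $\Gamma$ is unitary. The first includes the transition probability $|\scalar\Psi{U\Phi}|^2$ between unit vectors. The following fact is well known, cf.\ \cite{FS13}; we include the short proof.

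\begin{lemma}\label{lem:kinematic}
Every local maximum on $\SU$ of a function in \eqref{eq:objectives} is global. The only critical values of a transition probability on $\SU$ are $0$ and $1$.
\end{lemma}

\begin{proof}
At a critical point of the first function, $\sigma=U\varrho\,U^*$ commutes with $O$. For rank-one projections this gives the last statement. In general, take a common eigenbasis, with eigenvalues $\sigma_j$ and $o_j$. A rotation by $\theta$ in the $(j,k)$ plane changes $F$ by $-(\sigma_j-\sigma_k)(o_j-o_k)\sin^2\theta$. At a local maximum the two lists are therefore ordered in the same way, which determines the value of $F$.

The second function is invariant under phases, so we may work in $\mathrm U(n)$. It is analytic and not identically zero, hence positive at a local maximum $U$. Change the phase so that $\tr(\Gamma^*U)>0$. Then $U$ is also a local maximum of $\operatorname{Re}\tr(\Gamma^*\,\cdot\,)$. Varying one eigenvalue of $\Gamma^*U$ at a time gives $U=\Gamma$.
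\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $H_0$ have simple spectrum. There is an open set $\mathcal O\subset\mathcal P$ of full measure such that, for each $H_1\in\mathcal O$, there is $T_0>0$ for which the following holds whenever $T\geq T_0$. Let $\mathcal U$ be any normed space with $C_c^\infty(0,T)\subset\mathcal U\subset L^1(0,T)$.
\begin{enumerate}[label=\textit{(\roman*)},nosep,leftmargin=*]
\item The map $E_T\colon\mathcal U\to\SU$ is open and surjective.
\item No landscape of a function in \eqref{eq:objectives} has a trap in $\mathcal U$.
\item For every $R>0$ there is $h>0$ such that, in the space of step functions on any partition of $[0,T]$ with mesh at most $h$, none of these landscapes has a trap with $\norm u_{L^2}\leq R$.
\item Let $F\in C^2(\SU)$. If $DJ(u)w=0$ and $D^2J(u)(w,w)\leq0$ for all $w\in\mathcal U$, then $E_T(u)$ is a critical point of $F$. For a transition probability this forces $J(u)\in\{0,1\}$.
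\end{enumerate}
\end{theorem}

\begin{proof}
For each $H_1$ that satisfies Assumption~\ref{assump}, take an open neighbourhood in $\mathcal P$ on which Lemma~\ref{lem:twist} and \ref{A1} hold. Let $\mathcal O$ be the union of these neighbourhoods. It has full measure by Theorem~\ref{thm:generic}. Fix $H_1\in\mathcal O$ and take $T_0$ from Proposition~\ref{prop:index}.

Theorem~\ref{thm:open}, with $\mathcal K=\{u\}$ and $\mathcal S_k\subset C_c^\infty$, shows that $E_T$ is open at each $u\in\mathcal U$. So a local maximum of $J$ is mapped to a local maximum of $F$, and Lemma~\ref{lem:kinematic} gives (ii). Closed balls of $L^2$ are weakly compact in $L^1$. Hence the same argument, applied to any sequence of partitions whose mesh tends to zero, gives (iii).

We turn to surjectivity. Since $A$ and $B$ generate the Lie algebra of the compact semisimple group $\SU$, there is $T_1$ such that every element is reached at time exactly $T_1$, and hence at any later time, by a bounded control \cite[Theorem 7.2]{JS72}. By Sard's theorem the control may be taken regular, after doubling $T_1$ if necessary. Indeed, the same theorem allows piecewise constant controls with finitely many values. These form countably many finite-dimensional families, parametrised by the switching times, so $DE_{T_1}$ is surjective at one of them. It remains surjective when any second control is appended. A regular value of this kind is also attained by a control in $C_c^\infty$, by density of $C_c^\infty$ in $L^1$ and the implicit function theorem. Increasing $T_0$ to at least $2T_1$ completes (i).

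In (iv), both conditions extend by density to all $w\in L^1$. Let $p$ be the gradient at $0$ of $Y\mapsto F(E_T(u)e^Y)$, and suppose that $p\neq0$. By Eq.~\eqref{eq:magnus}, the pair $(u,-p/|p|)$ is singular on $[0,T]$, and $D^2J(u)(w,w)=Q_p(w)$ for $w\in\ker X$. Proposition~\ref{prop:index} provides $w\in\ker X$ with $Q_p(w)>0$, a contradiction.
\end{proof}

Let us return to infinite-dimensional systems, in the setting of \cite[Section 4]{BLP23}. Let $\hat H_0$ be a positive self-adjoint operator with compact resolvent on a Hilbert space $\H$. Denote its form domain by $\H^+$ and the dual space by $\H^-$, and let $P_n$ project onto its first $n$ eigenvectors.

\begin{corollary}\label{cor:galerkin}
Suppose that $\hat H_0$ has simple spectrum. In the Banach space of compact symmetric operators $\hat H_1\colon\H^+\to\H^-$ there is a dense $G_\delta$ set on which the following holds. For every $n\geq2$, the Galerkin approximation $P_n(\hat H_0+u(t)\hat H_1)P_n$, with its trace removed, has properties (i)--(iv) of Theorem~\ref{thm:main} for all $T$ larger than some $T_n$.
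\end{corollary}

\begin{proof}
The map that sends $\hat H_1$ to the traceless part of $P_n\hat H_1P_n$ is linear, continuous and onto the traceless Hermitian matrices. So the preimage of $\mathcal O$ is open and dense for each $n$, and Baire's theorem applies.
\end{proof}

Property (iv) is stable under perturbations. It therefore gives information on the landscape of the untruncated system when the coupling to the discarded levels is weak.

\begin{corollary}\label{cor:leakage}
Let $H_0$, $H_1$ and $T$ be as in Theorem~\ref{thm:main}, and let $R,\epsilon>0$. There is $\delta>0$ with the following property. Let $\H=\CC^n\oplus\H'$ be a Hilbert space and let $P$ project onto $\CC^n$. Let $\hat H_0=H_0\oplus H_0'$ and $\hat H_1$ be self-adjoint, with
\[
 \Vert\hat H_1\Vert\leq R,\qquad P\hat H_1P=H_1,\qquad\Vert(\mathbb I-P)\hat H_1P\Vert\leq\delta .
\]
Let $\hat J$ be the transition probability of the full system at time $T$ between unit vectors $\Phi,\Psi\in\CC^n$. Then every local maximum $u$ of $\hat J$ in $L^2(0,T)$ with $\norm u_{L^2}\leq R$ satisfies $\hat J(u)\leq\epsilon$ or $\hat J(u)\geq1-\epsilon$.
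\end{corollary}

\begin{proof}
Otherwise take counterexamples with $\delta_k\to0$. We may assume that $u_k\to u$ weakly in $L^2$, $\Phi_k\to\Phi$ and $\Psi_k\to\Psi$. Fix $w\in L^2$, and let $f_k(s)$ be the transition amplitude of the $k$-th system with control $u_k+sw$. By the Dyson series, $f_k$ is entire and $|f_k(s)|\leq\exp(R|s|\norm w_{L^1})$. For real $s$, Duhamel's formula shows that $f_k(s)$ differs from the $n$-level amplitude by at most $\delta_k\norm{u_k+sw}_{L^1}$.

By the weak continuity established in the proof of Theorem~\ref{thm:open}, $f_k(s)\to\scalar\Psi{E_T(u+sw)\Phi}$ for real $s$. By Vitali's theorem the derivatives converge too. So $u$ satisfies the hypotheses of Theorem~\ref{thm:main}(iv) while $\epsilon\leq J(u)\leq1-\epsilon$, which is impossible.
\end{proof}

In Theorem~\ref{thm:main}(iii) and Corollary~\ref{cor:leakage}, the number $R$ restricts the position of the maximum but not the variations around it. A hard bound on the amplitude does create traps, however long the time.

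\begin{proposition}\label{prop:bounded}
Let $c>0$ and suppose that $\tr((H_0+cH_1)H_1)\neq0$. For every $T>0$ there is a transition probability $J$ for which $u=c$ is a strict local maximum in $\{u\in L^1(0,T):|u|\leq c\}$, with $J(c)=\frac12$.
\end{proposition}

\begin{proof}
Let $H=H_0+cH_1$. The diagonal entries of $H_1$ in an eigenbasis of $H$ add up to zero and are not all zero. So there are orthonormal eigenvectors $\phi_1,\phi_2$ with $\mu:=\scalar{\phi_1}{H_1\phi_1}-\scalar{\phi_2}{H_1\phi_2}>0$. Put $\Phi=(\phi_1+\phi_2)/\sqrt2$, $\chi=(\phi_1+i\phi_2)/\sqrt2$ and $\Psi=e^{-iTH}\chi$. The corresponding rank-one projections satisfy $-i[\Pi_\Phi,\Pi_\chi]=\frac12(\Pi_{\phi_1}-\Pi_{\phi_2})$, and this operator commutes with $H$. By Eq.~\eqref{eq:magnus},
\[
 J(c+w)=\frac12+\frac\mu2\int_0^Tw+O(\norm w_{L^1}^2).
\]
Admissible variations satisfy $w\leq0$, so $\int_0^Tw=-\norm w_{L^1}$.
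\end{proof}

\section{Final Remarks}\label{sec:remarks}

Theorem~\ref{thm:main} asks for a generic system, enough time and unconstrained amplitudes. Each of these requirements has a reason. Special controllable systems have traps \cite{FS13}. For small $T$, the equation $W'=A_vW$ shows that every reachable propagator lies within $T\norm{H_0}$ of the group $\{e^{sB}\}$, so most targets cannot be reached. Under an amplitude bound, Proposition~\ref{prop:bounded} gives a trap for almost every system and every time.

The arguments of \cite{RHR04,RRW17} assume that singular controls are absent or can be disregarded. The proof above explains why they are harmless: along a sufficiently long singular trajectory, the directions that are missing at first order are recovered, with both signs, at second order. Genericity serves only to secure Assumption~\ref{assump}, so the conclusions hold for any particular system that satisfies it.

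Several questions are not settled here. The time $T_0$ comes from a compactness argument, and we have no estimate of its growth with $n$, nor of the number of steps that an optimisation algorithm needs. In particular, Corollary~\ref{cor:galerkin} does not imply that the untruncated system is free of traps at a fixed time. For that system we have only the perturbative statement of Corollary~\ref{cor:leakage}. Finally, we have treated one scalar control, which is the setting of \cite{RHR04}. With several controls, Lemma~\ref{lem:twist} would need a different compactness argument.

\end{document}
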